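\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,array}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mrq}{\mathsf{minrk}_q}
\newcommand{\rank}{\mathsf{rank}_q}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}

\title{The Circuit-Packing Bound for Index Codes Is Polynomially Tight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If the side information digraph of an index coding instance has $\nu$ vertex-disjoint circuits, then the sender can save $\nu$ transmissions. It is shown that when $\nu$ is the maximum number of such circuits, no index code, linear or not and of any block length, saves more than $O(\nu^{42})$. This follows from a polynomial form of the Erd\H{o}s--P\'osa theorem for digraphs: \emph{every digraph without $k$ vertex-disjoint circuits can be made acyclic by deleting $O(k^{42})$ vertices.} A bound depending only on $k$ was conjectured by Younger (1973) and proved by Reed, Robertson, Seymour, and Thomas (1996). To our knowledge, all earlier bounds are iterated exponentials.

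As an application, whether a digraph of order $n$ has min-rank $n-k$ over $\fq$ can be decided in time $(nq)^{\mathrm{poly}(k)}$.
\end{abstract}

\section{Introduction}

In Index Coding with Side Information (ICSI)~\cite{BK}, a sender broadcasts $n$ messages to $n$ receivers, each of which wants one message and already holds some of the others. An instance is described by a digraph $\D$. Bar-Yossef \emph{et al.}~\cite{BBJK} showed that the shortest scalar linear code has length equal to the \emph{min-rank} of $\D$. A basic question is which features of $\D$ make coding worthwhile.

Dau, Skachek, and Chee~\cite{DSC} approached this question through the instances of near-extreme rates. They characterized the connected graphs of min-rank $n-1$ and $n-2$, and showed that a digraph has min-rank $n$ exactly when it is acyclic. They left the digraphs of min-rank $n-1$ and $n-2$ open, and conjectured that the former are already hard to recognize. They also proved the \emph{circuit-packing bound}, found independently by Chaudhry \emph{et al.}~\cite{CASL}, which is the upper bound in
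\[
n-\tau_0(\D)\le \mrq(\D)\le n-\nu_0(\D).
\]
Here $\nu_0(\D)$ is the largest number of vertex-disjoint circuits, and $\tau_0(\D)$ is the smallest number of vertices meeting all circuits. Several families with $\nu_0=\tau_0$ are listed in~\cite{DSC}. Later, Ong~\cite{Ong} showed that the lower bound is attained whenever $\tau_0\le2$, which settles the case $n-1$.

How far apart the two bounds can be is an old problem in graph theory. Younger~\cite{Younger} conjectured that $\tau_0$ is bounded by a function of $\nu_0$. Reed, Robertson, Seymour, and Thomas~\cite{RRST} proved this with a non-elementary function. The work of Hatzel \emph{et al.}~\cite{HKMM} on the directed grid theorem gives a tower of exponentials of fixed height. Masa\v{r}\'ik \emph{et al.}~\cite{MMPRS} obtained polynomial bounds for relaxed packings, in which a vertex may lie on two or four circuits. We know of no earlier polynomial bound for disjoint circuits. The known lower bound, due to Alon (see~\cite{RRST}), has order $\nu_0\log\nu_0$.

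In this paper we prove that $\tau_0=O(\nu_0^{42})$ for all digraphs. This describes the digraphs of min-rank $n-k$ for every $k$, up to a polynomial. The table places the result, marked by a star, among the earlier ones. In it, $\mathsf{mm}$ is the size of a maximum matching and $c$ is an absolute constant.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Min-Rank & Connected graph & Digraph\\
\hline
$n$ & one vertex & $\nu_0=0$ \cite{DSC}\\
\hline
$n-1$ & star \cite{DSC} & $\tau_0=1$ \cite{Ong}\\
\hline
$n-k$ & $\mathsf{mm}\le k\le2\,\mathsf{mm}$ & $\nu_0\le k\le c\,\nu_0^{42}$ $(*)$\\
\hline
\end{tabular}
\end{center}

The plan of the proof comes from~\cite{RRST}: find a grid-like acyclic region, link its outputs back to its inputs, and apply the Erd\H{o}s--Szekeres theorem. Treating connections between paths as arcs ordered in time is an idea of~\cite{HKMM}. The choice between a tree with many leaves and a long path is borrowed from the undirected grid theorem~\cite{LS,CC}.

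Three ingredients keep our losses polynomial. First, we start from Seymour's theorem on fractional packings~\cite{Seymour}. It supplies circuits that pass through a minimum feedback vertex set only a few times, and this lets the return paths avoid the region. Second, the region is found by resampling a random walk twice, with no use of Ramsey's theorem. Third, the tree is grown one leaf at a time, at polynomial cost per leaf.

Section~\ref{sec:not} fixes notation. Section~\ref{sec:icsi} recalls the ICSI problem and states the main theorem. Section~\ref{sec:routing} studies routing in acyclic digraphs, and Section~\ref{sec:tight} proves the main theorem. Section~\ref{sec:alg} treats the complexity of near-extreme min-ranks, and Section~\ref{sec:open} lists open problems.

\section{Notation and Definitions}
\label{sec:not}

We write $[n]=\{1,\ldots,n\}$. Digraphs are finite and have no loops or parallel arcs. Walks, paths, and circuits are directed. A path may consist of one vertex, and two opposite arcs form a circuit. \emph{Disjoint} means vertex-disjoint.

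A \emph{feedback vertex set} of $\D$ is a set $X$ of vertices such that $\D-X$ is acyclic. Its minimum size is $\tau_0(\D)$. A \emph{fractional packing} gives the circuits nonnegative weights so that the circuits through any vertex have total weight at most one. The largest total weight of a fractional packing is denoted by $\nu^*(\D)$. It is attained by rational weights. We need the following slightly weakened form of Seymour's theorem.

\begin{theorem}[\cite{Seymour}]
\label{thm:seymour}
There is a constant $c_0$ such that every digraph $\D$ with a circuit satisfies
\[
\tau_0(\D)\le c_0\,\nu^*(\D)\log^2\big(4\nu^*(\D)\big).
\]
\end{theorem}

We also use three classical results.
\begin{itemize}
\item (Menger) If no set of fewer than $r$ vertices meets every path from a set $A$ to a set $B$, then there are $r$ disjoint paths from $A$ to $B$.
\item (Tur\'an) A graph on $M$ vertices with no independent set of size $k\ge2$ has at least $\frac M2\big(\frac M{k-1}-1\big)$ edges.
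\item (Erd\H{o}s--Szekeres) A sequence of more than $(a-1)(b-1)$ distinct numbers has an increasing subsequence of length $a$ or a decreasing one of length $b$.
\end{itemize}

\section{The Index Coding with Side Information Problem}
\label{sec:icsi}

Let $\D$ have vertex set $[n]$. The sender holds $x_1,\ldots,x_n\in\fq^t$. Receiver $i$ knows $x_j$ for every arc $(i,j)$ of $\D$. An \emph{index code} of rate $\kappa/t$ is a map $\fq^{nt}\to\fq^\kappa$ whose value allows each receiver $i$ to recover $x_i$. The \emph{broadcast rate} $\beta_q(\D)$ is the infimum of the rates of all index codes, over all block lengths $t$.

A matrix in $\fq^{n\times n}$ \emph{fits} $\D$ if its diagonal entries are nonzero and its other nonzero entries all correspond to arcs. The \emph{min-rank} $\mrq(\D)$ is the least rank of such a matrix.

\begin{theorem}[\cite{BBJK,AHLSW,CASL,DSC}]
\label{thm:sandwich}
For every digraph $\D$ of order $n$,
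\[
n-\tau_0(\D)\le\beta_q(\D)\le\mrq(\D)\le n-\nu_0(\D).
\]
\end{theorem}

Our main result relates the two ends of this chain.

\begin{theorem}
\label{thm:main}
There is an absolute constant $c$ such that every digraph $\D$ satisfies
\[
\tau_0(\D)\le c\,\nu_0(\D)^{42}.
\]
\end{theorem}

\begin{corollary}
\label{cor:codes}
For every digraph $\D$ of order $n$ and every $q$,
\[
\nu_0(\D)\le n-\mrq(\D)\le n-\beta_q(\D)\le c\,\nu_0(\D)^{42}.
\]
\end{corollary}

Thus, if any index code saves $k$ transmissions per message symbol, then a scalar linear code built from disjoint circuits saves $\Omega(k^{1/42})$, over every field. Applying Theorem~\ref{thm:main} to the line digraph, as in~\cite{DSC}, gives the same inequality for feedback arc sets and arc-disjoint circuits.

\section{Routing in Acyclic Digraphs}
\label{sec:routing}

In this section $\A$ is an acyclic digraph. We write $u\preceq v$ if $\A$ has a path from $u$ to $v$, and $u\prec v$ if in addition $u\ne v$. Every walk in $\A$ is a path. Here, in Section~\ref{sec:tight}, and in the Appendix, $k\ge2$ is an integer and
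\[
s=2k^2,\qquad w=17k^3.
\]

\subsection{Ladders and Tracks}

\begin{definition}
A \emph{ladder} is a sequence of vertices $z_0\prec z_1\prec\cdots\prec z_m$ with $m\ge2$. Its \emph{windows} are the sets
\[
W_t=\{v:\ z_{t-1}\preceq v\prec z_t\},\qquad t\in[m].
\]
A \emph{track} is a path of $\A$ that meets every window.
\end{definition}

Two properties follow at once from the definition.
\begin{enumerate}
\item[(W1)] If $u\in W_t$, $v\in W_{t'}$, and $t<t'$, then $u\prec v$. So the windows are disjoint, and a path visits them in increasing order.
\item[(W2)] From every vertex of $W_t$ to every vertex of $W_{t+1}$ there is a path inside $W_t\cup W_{t+1}$, namely one through $z_t$.
\end{enumerate}

\begin{lemma}
\label{lem:tracks}
If no set of fewer than $w$ vertices meets every track, then there are $w$ disjoint tracks.
\end{lemma}
\begin{proof}
Let $\A'$ consist of the arcs $(u,v)$ of $\A$ for which some $j\in[m-1]$ satisfies $z_{j-1}\preceq u$ and $v\prec z_{j+1}$. Every track contains a path of $\A'$ from $W_1$ to $W_m$. By Menger's theorem, $\A'$ has $w$ disjoint such paths.

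We check that each of them is a track. Given $t\in[m-1]$, let $v$ be the first vertex on the path with $z_t\preceq v$. It exists, and it has a predecessor $u$. The index $j$ belonging to the arc $(u,v)$ satisfies $j\le t$, since $z_{j-1}\preceq u$ and $z_t\not\preceq u$. Hence $v\prec z_{t+1}$, and so $v\in W_{t+1}$.
\end{proof}

\subsection{Moving Between Tracks}

For the rest of this section, fix a ladder, disjoint tracks $P_1,\ldots,P_w$, and a topological order $<$ of $\A$. For an interval $J=\{a,\ldots,b\}\subseteq[m]$, put
\[
V_J=\{v:\ z_{a-1}\le v<z_b\}.
\]
This set contains $W_t$ for all $t\in J$, and it contains every path of $\A$ whose ends it contains. So each $P_i$ meets $V_J$ in a nonempty subpath. We call its ends the \emph{entry} and the \emph{exit} of $P_i$ in $J$.

\begin{definition}
Let $I\subseteq[w]$. The interval $J$ \emph{realizes} an injection $\phi:I\to[w]$ if $\A$ has disjoint paths, one for each $i\in I$, from the entry of $P_i$ to the exit of $P_{\phi(i)}$.
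\end{definition}

Every interval realizes the identity, and restrictions of realized maps are realized. Maps realized by adjacent intervals can be composed, because on each track the exit from the first interval is followed by the entry to the second. In particular, a map realized by $J$ is realized by every larger interval.

\begin{lemma}
\label{lem:transfer}
Let $I,I'\subseteq[w]$ have size $r$. If $|J|\ge2r$, then $J$ realizes some bijection from $I$ to $I'$.
\end{lemma}
\begin{proof}
A set $S$ of fewer than $r$ vertices misses some $P_i$ with $i\in I$ and some $P_j$ with $j\in I'$. It also misses two consecutive windows with indices in $J$. By (W2), some path from the entry of $P_i$ to the exit of $P_j$ avoids $S$. Now apply Menger's theorem.
\end{proof}

Lemma~\ref{lem:transfer} gives no control over the bijection. To gain control we use the following structure.

\begin{definition}
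A \emph{chord} from $i$ to $j\ne i$ is a path from $P_i$ to $P_j$ with no inner vertex on $P_1\cup\cdots\cup P_w$. A \emph{chord tree in $J$} is a rooted tree whose nodes are elements of $[w]$, together with a chord inside $V_J$ from each node to each of its children. For every node $j$ other than the root, the chord entering $j$ must end on $P_j$ no later than any chord leaving $j$ starts. A \emph{leaf} is a node with no children. A chord tree in which $j_1$ is the root and each $j_{a+1}$ is the only child of $j_a$ is a \emph{staircase along} $(j_1,\ldots,j_r)$.
\end{definition}

By following tracks and chords alternately, we obtain:
\begin{enumerate}
\item[(T)] Let $j$ be a descendant of $i$ in a chord tree in $J$. Then $J$ realizes the map that sends $i$ to $j$ and fixes every index not on the tree path from $i$ to $j$.
\end{enumerate}

\begin{lemma}
\label{lem:dichotomy}
If $|J|=16k^3$, then at least one of the following holds.
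\begin{enumerate}
\item There is a chord tree in $J$ with at least $2k$ leaves.
\item There are $2k$ disjoint subintervals of $J$, each containing a staircase along the same sequence $(j_1,\ldots,j_{2s})$.
\end{enumerate}
\end{lemma}

The proof is given in the Appendix. Either outcome lets us respond to an arbitrary system of return paths by forming many cycles.

\begin{proposition}
\label{prop:router}
If $|J|=17k^4$, then there are $I,I'\subseteq[w]$ with $|I|=|I'|\le s$ and the following property. For every bijection $\sigma:I'\to I$, the interval $J$ realizes an injection $\phi:I_0\to I'$, with $I_0\subseteq I$, such that $\sigma\circ\phi$ is a permutation of $I_0$ with $k$ cycles.
\end{proposition}
\begin{proof}
Split $J$ into $k$ consecutive \emph{stages}. Each stage consists of an interval of length $k^3\ge4k$ followed by an interval of length $16k^3$. Apply Lemma~\ref{lem:dichotomy} to the second interval of each stage. It is convenient to think of a realized map as moving tokens between tracks.

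\medskip\noindent
\textbf{Case 1:} Some stage has $2k$ staircases along $(j_1,\ldots,j_{2s})$.

Let $I=\{j_1,\ldots,j_s\}$ and $I'=\{j_{s+1},\ldots,j_{2s}\}$, ordered by subscript. Every increasing injection from a subset of $I$ of size at most $2k$ into $I'$ is realized. Indeed, move the tokens one at a time, starting from the largest and using one staircase for each. No other token lies between the start and the target of the moving token, so (T) applies.

Since $s>(k-1)(2k-1)$, there is a set $I_0'\subseteq I'$ that either has size $k$ with $\sigma$ increasing on it, or has size $2k$ with $\sigma$ decreasing on it. Let $I_0=\sigma(I_0')$, and let $\phi:I_0\to I_0'$ be the increasing bijection. Then $\sigma\circ\phi$ is the identity on $k$ points or the reversal of $2k$ points. Both have $k$ cycles.

\medskip\noindent
\textbf{Case 2:} Every stage $a\in[k]$ has a chord tree with at least $2k$ leaves.

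Let $\rho_a$ be its root, and let $\Lambda_a$ be a set of $2k-a$ of its leaves. For $a\ge2$, Lemma~\ref{lem:transfer} shows that the first interval of stage $a$ realizes a bijection
\[
\psi_a:\Lambda_{a-1}\to\Lambda_a\cup\{\rho_a\}.
\]
Give distinct labels to the $2k$ elements of $\Lambda_1\cup\{\rho_1\}$, and carry them forward by $\psi_2,\ldots,\psi_k$. In stage $a$ one label arrives at $\rho_a$ and goes no further. Call it $\alpha_a$. The other $k$ labels, called \emph{final}, lie in $\Lambda_a$ in every stage $a$.

Let $I$ consist of the initial positions of $\alpha_1,\ldots,\alpha_k$, and let $I'=\Lambda_k$. Place a token on each $\alpha_a$, and assign the tokens distinct final labels as targets. In stage $a$, move the token at $\rho_a$ to its target. The target is an unoccupied leaf and all other tokens are at leaves, so (T) applies. Hence every bijection from $I$ to $I'$ is realized, and we take $\phi=\sigma^{-1}$.
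\end{proof}

\section{Tightness of the Circuit-Packing Bound}
\label{sec:tight}

Throughout this section, $\D$ is a digraph with a circuit, $X$ is a minimum feedback vertex set, and $\A=\D-X$. Ladders and tracks are taken in $\A$.

\subsection{From Return Walks to Disjoint Circuits}

A \emph{pass} of a walk in $\D$ is a maximal subwalk that avoids $X$. Each pass is a path of $\A$. A \emph{return walk} for a ladder is a walk in $\D$ with at least two passes, the first and last of which are tracks.

\begin{lemma}
\label{lem:closing}
Let $p$ be a positive integer, and consider a ladder with $216k^6p$ windows and $w$ disjoint tracks. Suppose there is a random return walk $R$, always having at most $p$ passes, that contains any given vertex with probability at most $1/(2s)$. Then $\nu_0(\D)\ge k$.
\end{lemma}
\begin{proof}
Put $g=6sp$, and divide the windows into $g$ blocks of $18k^4$ consecutive windows. The vertices $z_i$ with $18k^4\mid i$ form a coarser ladder, with windows $U_1,\ldots,U_g$. The set $U_t$ contains all windows of the $t$th block. In particular, every track meets every $U_t$.

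\medskip\noindent
\emph{Choosing a block.}
Call $t$ \emph{bad} for $R$ if, for some pass of $R$, the set $U_t$ is among the first $2s$ coarse windows that the pass meets. At most $2sp$ values are bad. As $g-2s\ge4sp$, we can fix $t\le g-2s$ that is bad with probability at most $1/2$.

Let $J$ be an interval of $17k^4$ indices in the $t$th block, containing neither the first nor the last index of that block. Take $I,I'$ from Proposition~\ref{prop:router}, and let $h=|I|\le s$. Let $A$ be the set of entries of the tracks indexed by $I$. Let $B$ be the set of exits of the tracks indexed by $I'$. These sets are disjoint.

Put $Y=U_t\cap V_J$. Each track visits the first window of the block before its entry, and the last window after its exit. Therefore every path of $\A$ from an entry to an exit lies in $Y$.

\medskip\noindent
\emph{Claim.} For every set $S$ of fewer than $h$ vertices, $\D-S$ has a walk from $B$ to $A$ with no inner vertex in $Y$.

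\medskip
The probability that $R$ meets $S$ is less than $1/2$. So we can fix an outcome $R$ that avoids $S$ and for which $t$ is not bad. Choose $i\in I$ and $j\in I'$ such that $P_i$ and $P_j$ avoid $S$. Let $Q$ be the first pass of $R$, and let $Q'$ be the next pass that meets $U_t$. It exists because the last pass is a track.

At least $2s$ coarse windows follow $U_t$. Hence some $b>t$ has $(U_b\cup U_{b+1})\cap S=\varnothing$.

Since $t$ is not bad, $Q'$ meets $U_a$ for at least $2s$ values $a<t$. For at most $2(s-1)$ of them, $U_a\cup U_{a+1}$ meets $S$. So we can choose $a<t-1$ such that $Q'$ meets $U_a$ and $(U_a\cup U_{a+1})\cap S=\varnothing$.

The required walk has five parts.
\begin{enumerate}
\item Follow $P_j$ from its exit to $U_b$.
\item By (W2), go inside $U_b\cup U_{b+1}$ to a vertex of $Q$ in $U_{b+1}$.
\item Follow $R$ to a vertex of the pass $Q'$ in $U_a$.
\item By (W2), go inside $U_a\cup U_{a+1}$ to a vertex of $P_i$ in $U_{a+1}$.
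\item Follow $P_i$ to its entry.
\end{enumerate}
All parts avoid $S$. Parts 1 and 5 meet $V_J$ only at the ends of the walk. Parts 2 and 4 avoid $U_t$. So does part 3, by (W1) and the choice of $Q'$. This proves the claim.

\medskip\noindent
\emph{Forming the circuits.}
Apply Menger's theorem in $\D-(Y\setminus(A\cup B))$. We obtain $h$ disjoint paths from $B$ to $A$. Every vertex of $A\cup B$ is an end of one of them, so they have no inner vertex in $Y$. They define a bijection $\sigma:I'\to I$.

Take $\phi:I_0\to I'$ from Proposition~\ref{prop:router}. The paths realizing $\phi$ lie in $Y$. Add to them those paths from $B$ to $A$ that start at the exits indexed by $\phi(I_0)$. The union consists of disjoint circuits, one for each of the $k$ cycles of $\sigma\circ\phi$.
\end{proof}

\subsection{From a Fractional Packing to a Ladder}

Put
\[
K=\nu^*(\D),\qquad \ell=\lceil 2\tau_0(\D)/K\rceil .
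\]
Call a circuit \emph{light} if it has at most $\ell$ vertices in $X$.

\begin{lemma}
\label{lem:ladder}
Suppose that $\nu_0(\D)<k$. Let $m\ge2$ be an integer such that
\[
\eta:=2^{31}k^2m^5\ell^3/K\le1 .
\]
Then there is a ladder with $m$ windows and a random tuple $(T,C_1,\ldots,C_m)$ with the following properties.
\begin{enumerate}
\item $T$ is a track, and each $C_t$ is a light circuit containing a vertex of $T\cap W_t$.
\item Any given vertex lies in $T\cup C_1\cup\cdots\cup C_m$ with probability at most $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L=6m+2\le8m$. The hypothesis gives $K>28kL\ell$.

\medskip\noindent
\textbf{Step 1: Crossings.}
In an optimal fractional packing, the circuits that are not light have total weight at most $|X|/\ell\le K/2$. Discard them and clear denominators. This yields a list of $M$ light circuits, with repetitions, such that each vertex lies on at most $2M/K$ members. By repeating the list, we may assume that $M\ge k^2$ and that $28kL\ell$ divides $M$.

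No $k$ members are disjoint. By Tur\'an's theorem, at least $M^2/(2k)$ pairs of members intersect. At most $\ell M^2/K\le M^2/(4k)$ pairs share a vertex of $X$. Select exactly $M^2/(4k)$ pairs that intersect outside $X$, and choose one common vertex outside $X$ for each. A selected pair with its vertex is a \emph{crossing}.

Deleting $X$ cuts each member into at most $\ell$ paths, called \emph{strands}. Record each crossing on both of its members, on the strands containing its vertex. Order the records on each strand by position, breaking ties arbitrarily. Divide them into consecutive \emph{groups} of
\[
d=\frac{M}{14kL\ell}>\frac{2M}{K}
\]
records, leaving fewer than $d$ ungrouped on each strand. There are $M^2/(2k)=7L\ell Md$ records and at most $\ell M$ strands. So the number $N$ of groups satisfies
\begin{equation}
\label{eq:N}
6L\ell M\le N\le7L\ell M .
\end{equation}

\medskip\noindent
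\textbf{Step 2: A digraph on the groups.}
For a group $\alpha$, let $\alpha^+$ be the second group after $\alpha$ on its strand, if there is one. Define a digraph $\HH$ on the groups. It has an arc $(\alpha,\beta)$ when some crossing has one record in $\alpha^+$ and its other record in $\beta$. Two members share at most one crossing, so the arc determines the crossing. Denote its vertex by $x(\alpha,\beta)$. For the same reason, the out-neighbors of a group lie on distinct members.

For consecutive arcs $(\alpha,\beta)$ and $(\beta,\delta)$ of $\HH$,
\begin{equation}
\label{eq:progress}
x(\alpha,\beta)\prec x(\beta,\delta),
\end{equation}
and the strand of $\beta$ joins these two vertices. Indeed, they are recorded in $\beta$ and $\beta^+$, respectively. They differ because the $d>2M/K$ crossings of the group in between cannot all occur at one vertex.

All in-degrees and out-degrees in $\HH$ are at most $d$. At most $2\ell M$ groups $\alpha$ have no $\alpha^+$, and at most $\ell Md$ records are ungrouped. Hence $\HH$ has at least $(N-3\ell M)d$ arcs.

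Add at most $3\ell Md$ dummy arcs, allowing loops and parallel arcs, to make all degrees equal to $d$. The result has $Nd^L$ walks with $L$ arcs, and at most $3L\ell Md^L$ of them use a dummy arc. By~\eqref{eq:N}, the set $\Omega$ of walks $\gamma=(\gamma_0,\ldots,\gamma_L)$ in $\HH$ satisfies
\[
|\Omega|\ge Nd^L/2 .
\]

\medskip\noindent
\textbf{Step 3: Resampling twice.}
For $\gamma\in\Omega$ and $0<i<L$, an \emph{option} at position $i$ is a group $\beta$ such that $(\gamma_{i-1},\beta)$ and $(\beta,\gamma_{i+1})$ are arcs. Call $\gamma$ \emph{good} if each such position has at least
\[
\theta=\frac{d^2}{8LN}\ge\frac{M}{2^{14}k^2L^4\ell^3}
\]
options. At most $N^2\theta d^{L-2}$ walks fail at a given position $i$: choose $\gamma_{i-1}$ and $\gamma_{i+1}$, then $\gamma_i$, and then extend in both directions. So the fraction of $\Omega$ that is not good is at most $2LN\theta/d^2=1/4$.

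Choose $\gamma\in\Omega$ uniformly. Obtain $\gamma'$ by replacing the group at each odd position with an independent uniform option. Then $\gamma'$ is also uniform on $\Omega$, so both walks are good with probability at least $1/2$. \emph{Fix} a good walk $\gamma$ for which $\gamma'$ is good with conditional probability at least $1/2$.

For this fixed $\gamma$, draw $\gamma'$ conditioned on being good. Then obtain $\gamma''\in\Omega$ from $\gamma'$ by replacing the group at each even position $0<i<L$ with an independent uniform option.

Let $v$ be a vertex and let $0<i<L$. The options at a position lie on distinct members, and at most $2M/K$ members contain $v$. The conditioning at most doubles probabilities. So, for odd and even $i$ alike,
\begin{equation}
\label{eq:spread}
\Pr[\text{the member carrying $\gamma_i''$ contains $v$}]\le\frac{4M}{K\theta}.
\end{equation}

\medskip\noindent
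\textbf{Step 4: The ladder.}
For $i\in[L]$ write $x_i=x(\gamma_{i-1},\gamma_i)$. Define $x_i'$ and $x_i''$ in the same way from $\gamma'$ and $\gamma''$. By~\eqref{eq:progress}, the fixed vertices
\[
z_t=x_{6t+2},\qquad 0\le t\le m,
\]
form a ladder. Let $T$ be the path through $x_1'',\ldots,x_L''$ along the strands of $\gamma_1'',\ldots,\gamma_{L-1}''$.

Let $t\in[m]$ and $i=6t-4$. The walks $\gamma$ and $\gamma'$ agree at the even positions $i$ and $i+4$. The walks $\gamma'$ and $\gamma''$ agree at the odd positions $i+1$ and $i+3$. Repeated use of~\eqref{eq:progress} gives
\[
x_i\prec x'_{i+1}\prec x''_{i+2}\prec x''_{i+3}\prec x'_{i+4}\prec x_{i+5}\prec x_{i+6}.
\]
The ends of this chain are $z_{t-1}$ and $z_t$. Hence $x''_{6t-2}\in W_t$, and $T$ is a track. Let $C_t$ be the member carrying $\gamma''_{6t-2}$. It contains $x''_{6t-2}$, which proves the first property.

The members carrying $\gamma_1'',\ldots,\gamma_{L-1}''$ cover $T$ and all the $C_t$. By~\eqref{eq:spread}, their union contains a given vertex with probability at most
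\[
\frac{4LM}{K\theta}\le\frac{2^{16}k^2L^5\ell^3}{K}\le\eta .\qedhere
\]
\end{proof}

\subsection{The Polynomial Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The theorem is trivial for acyclic digraphs. Otherwise let $k=\nu_0(\D)+1\ge2$, and put
\[
m_1=648k^6\ell,\qquad m=km_1 .
\]
We claim that the number $\eta$ of Lemma~\ref{lem:ladder} exceeds $1/(9k^4)$.

Suppose not, and take the ladder and the random tuple from that lemma. Since $w\eta<1$, no set of fewer than $w$ vertices meets every track. By Lemma~\ref{lem:tracks}, there are $w$ disjoint tracks.

Take $k$ independent copies of the random tuple. For $a\in[k]$, put
\[
t_a=1+(a-1)(m_1+1)\le m .
\]
From the $a$th copy, keep the track $T_a$, the circuit $Z_a$ with index $t_a$, and a vertex $y_a\in T_a\cap Z_a\cap W_{t_a}$.

The circuits $Z_1,\ldots,Z_k$ are never pairwise disjoint. So there are fixed indices $a<b$ such that $Z_a$ and $Z_b$ intersect with probability at least $2/k^2$. Condition on this event, and define a walk $R$ as follows. Follow $T_b$ from its start to $y_b$. Follow $Z_b$ to its first vertex on $Z_a$, and then $Z_a$ to $y_a$. Finally, follow $T_a$ to its end.

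The walk $R$ visits $X$ at most $2\ell$ times, so it has at most $3\ell$ passes. It goes from $W_{t_b}$ back to $W_{t_a}$, so by (W1) it has at least two passes. Its first and last passes both meet all of
\[
W_{t_a+1},\ldots,W_{t_a+m_1}.
\]
Thus $R$ is a return walk for the ladder $z_{t_a},\ldots,z_{t_a+m_1}$, which inherits the $w$ disjoint tracks. After the conditioning, $R$ contains any given vertex with probability at most
\[
\frac{k^2}{2}\cdot2\eta\le\frac1{9k^2}<\frac1{2s}.
\]
Lemma~\ref{lem:closing} with $p=3\ell$ gives $\nu_0(\D)\ge k$. This contradiction proves the claim.

The claim says that
\[
K<9\cdot2^{31}k^6m^5\ell^3=O(k^{41}\ell^8).
\]
By Theorem~\ref{thm:seymour}, $\ell=O(\log^2(4K))$. It follows that $\log(4K)=O(\log k)$, and therefore
\[
\tau_0(\D)\le K\ell=O(k^{41}\log^{18}k)=O(\nu_0(\D)^{42}).\qedhere
\]
\end{proof}

\section{The Complexity of Near-Extreme Min-Ranks}
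\label{sec:alg}

We now show that min-ranks close to $n$ can be computed exactly. The algorithm sweeps an acyclic digraph in the manner of Fortune, Hopcroft, and Wyllie~\cite{FHW}. The closest earlier result is that of Iwama \emph{et al.}~\cite{INPRY}, who solved linear network coding for a fixed number of source--sink pairs over a fixed field in polynomial time. Theorem~\ref{thm:main} is what makes the exponent below polynomial in $n-\mrq(\D)$.

\begin{proposition}
\label{prop:dp}
If $\D$ has order $n$ and $\tau=\tau_0(\D)\ge1$, then $\mrq(\D)$ can be computed in time $(nq)^{O(\tau^3)}$.
\end{proposition}
\begin{proof}
Find a minimum feedback vertex set $X$ by exhaustive search. Split each $x\in X$ into a source $x^+$, which takes its outgoing arcs, and a sink $x^-$, which takes its incoming arcs. The result is acyclic. Fix a topological order in which the sinks $x^-$ come last.

After scaling rows, a matrix fitting $\D$ has the form $\boldsymbol I-\boldsymbol G$, where $\boldsymbol G$ assigns an arbitrary weight $g_e\in\fq$ to each arc $e$. The weight of a path is the product of the weights of its arcs. Let $\boldsymbol F$ be the $\tau\times\tau$ matrix whose $(x,y)$ entry is the total weight of the paths from $x^+$ to $y^-$. The restriction of $\boldsymbol G$ to $\D-X$ is nilpotent. Taking the Schur complement gives
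\[
\rank(\boldsymbol I-\boldsymbol G)=n-\tau+\rank(\boldsymbol I-\boldsymbol F).
\]
It therefore suffices to list all attainable matrices $\boldsymbol F$.

Given $\boldsymbol F$, choose weights that attain it with as few nonzero arcs as possible. We claim that at most $\tau^2$ nonzero arcs leave any initial segment of the order. A path uses at most one of these arcs. So $\boldsymbol F=\boldsymbol F_0+\sum_e g_e\boldsymbol F_e$, where the sum is over these arcs and the matrices $\boldsymbol F_0,\boldsymbol F_e$ do not depend on their weights. With more than $\tau^2$ terms, there would be a nontrivial relation $\sum_e\lambda_e\boldsymbol F_e=0$. Subtracting a suitable multiple of $(\lambda_e)$ from $(g_e)$ would then make one more weight zero without changing $\boldsymbol F$. This proves the claim.

For an arc $e$, let $f_e\in\fq^X$ list the total weights of the paths that start at the various $x^+$ and end with $e$. The \emph{state} of an initial segment is the set of nonzero arcs leaving it, together with their vectors. By the claim we need only states with at most $\tau^2$ arcs, and there are at most $(1+n^2q^\tau)^{\tau^2}$ of these.

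Compute the reachable states one vertex at a time. When a vertex $v$ is added, let $f_v$ be the unit vector of $x$ if $v=x^+$, and otherwise the sum of the vectors on the arcs entering $v$. Remove those arcs from the state. Then add any arcs $e$ leaving $v$, with vectors $g_ef_v$ for arbitrary nonzero $g_e$, keeping at most $\tau^2$ arcs in total. When only the sinks remain, column $y$ of $\boldsymbol F$ is the sum of the vectors entering $y^-$. This lists all attainable $\boldsymbol F$ within the stated time.
\end{proof}

\begin{theorem}
\label{thm:alg}
Given a digraph $\D$ of order $n$ and an integer $k\ge1$, one can decide in time $(nq)^{O(k^{126})}$ whether $\mrq(\D)\ge n-k$, and if so compute $\mrq(\D)$.
\end{theorem}
\begin{proof}
Search exhaustively for a feedback vertex set of size at most $ck^{42}$. If there is none, then $\nu_0(\D)>k$ by Theorem~\ref{thm:main}, and so $\mrq(\D)<n-k$. If $\D$ is acyclic, its min-rank is $n$. Otherwise apply Proposition~\ref{prop:dp}.
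\end{proof}

Over a fixed finite field, digraphs of min-rank $n-k$ can thus be recognized in polynomial time for constant $k$, and in quasi-polynomial time for polylogarithmic $k$. Unless $\mathrm P=\mathrm{NP}$, the transition from easy to hard sought in~\cite{DSC} does not occur at any constant distance from $n$.

On the other hand, for every $\varepsilon>0$ the problem is NP-hard when $k$ may be as large as $n^\varepsilon$. Indeed, deciding whether a graph has min-rank at most three is NP-complete~\cite{Peeters}, and adding isolated vertices does not change the difference between order and min-rank.

\section{Conclusion and Open Problems}
\label{sec:open}

The minimum size of a feedback vertex set is bounded by a polynomial in the number of disjoint circuits. Consequently, the savings of circuit packing, of scalar linear codes, and of arbitrary index codes are all polynomially related. We have not optimized the exponent $42$, and it is far from the known lower bound.

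\medskip\noindent
\textbf{Open Problem I:} Is $\tau_0\le\nu_0^{1+o(1)}$? By Theorem~\ref{thm:seymour}, it would suffice to prove this with $\nu^*$ in place of $\tau_0$.

\medskip\noindent
\textbf{Open Problem II:} Prove the weaker statement that scalar linear codes always save $\tau_0^{1-o(1)}$ transmissions.

\medskip\noindent
\textbf{Open Problem III:} Determine the best dependence on $k$ in Theorem~\ref{thm:alg}.

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:dichotomy}]
We first show how to extend a chord tree.

\medskip\noindent
\emph{Claim.} Let $\T$ be a chord tree whose chords all precede $V_{\{t,t+1\}}$ in the topological order. Then $\T$ extends to a chord tree on all of $[w]$ by adding chords inside $V_{\{t,t+1\}}$.

\medskip
Call a vertex of $V_{\{t,t+1\}}$ \emph{reached} if $\A$ has a path to it from the entry in $\{t,t+1\}$ of some $P_i$ with $i\in\T$. By (W2), every $P_j$ has a reached vertex. Let $e_j$ be the first one.

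For $j\notin\T$, take a path that witnesses that $e_j$ is reached. Consider its last vertex before $e_j$ that lies on one of $P_1,\ldots,P_w$, say on $P_i$. This vertex is reached. Hence $i\ne j$, and the vertex does not precede $e_i$. Make $i$ the parent of $j$, with the rest of the path as the chord.

We have $e_i\prec e_j$, so following parents leads into $\T$. The chord entering a new node $j$ ends at $e_j$, and every chord leaving $j$ starts at or after $e_j$. At a node of $\T$, the new chords come after the old ones. This proves the claim.

\medskip
Put $b=2k$ and $r=2s$. Then
\[
|J|=2b^3,\qquad w\ge b(2r+1).
\]
Split $J$ into $b$ \emph{phases}, each consisting of $b^2$ intervals of length two. Suppose that neither conclusion of the lemma holds. We start from a tree with one node. We show that in each phase the tree can gain one leaf while gaining at most $r+1$ nodes. After $b-1$ phases it has $b$ leaves, a contradiction.

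Let $\T$ be the tree at the start of a phase. It has fewer than $b$ leaves and at most $b(r+1)$ nodes. Apply the claim to $\T$ separately in each of the $b^2$ intervals of the phase.

Each extension has fewer than $b$ leaves and at least $br$ new nodes. So some path from the root to a leaf contains at least $r$ new nodes. This gives a staircase in the corresponding interval along a sequence
\[
(u,j_1,\ldots,j_r),\qquad u\in\T,\quad j_1,\ldots,j_r\notin\T .
\]
Fix one such staircase for each interval.

\medskip\noindent
\textbf{Case 1:} For some interval, $u$ is not a leaf of $\T$.

Add $j_1$ as a child of $u$. This gains one leaf and one node.

\medskip\noindent
\textbf{Case 2:} For every interval, $u$ is a leaf of $\T$.

Then at least $b$ of the staircases start at the same leaf $u$. Their sequences are not all equal, since the second conclusion fails. Take two different sequences, $(u,j_1,\ldots,j_r)$ from an earlier interval and $(u,j_1',\ldots,j_r')$ from a later one. Let $a$ be the first index with $j_a\ne j_a'$, and put $j_0=u$.

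Attach $j_1,\ldots,j_a$ below $u$, using the chords of the earlier staircase. Then attach $j_a'$ as a second child of $j_{a-1}$, using the chord of the later staircase. The node $j_a'$ differs from $j_1,\ldots,j_a$, and its chord comes after all the other chords. So the result is a chord tree. The leaf $u$ has been replaced by the two leaves $j_a$ and $j_a'$, and at most $r+1$ nodes have been added.
\end{proof}

\end{document}
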